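\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}

\title[Frobenius traces of curves of large genus]{Effective bounds toward the Sato--Tate conjecture for curves of large genus}
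\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional weak fourth moment bound for the Frobenius traces of an arbitrary curve of genus $g\geq 2$ over a number field, and of every isogeny factor of its Jacobian. For a curve over $\Q$ with an equation of degree $n$ and height $H$, the normalized traces have root mean square $O(g^{3/4}(\log nH)^{1/4})$, where Weil's bound gives $2g$. The estimate extends to primes for which Weil's bound is trivial. The proof uses no $L$-functions.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over a number field $K$, and let $J$ be its Jacobian. For a prime $\kp$ of good reduction, put $a_C(\kp)=\N\kp+1-\#C(\F_\kp)$. Weil proved that
\begin{equation}
\label{eqn:Weil}
|a_C(\kp)|\leq 2g\sqrt{\N\kp}.
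\end{equation}
The generalized Sato--Tate conjecture \cite[Chapter 8]{Serre} predicts that $a_C(\kp)/\sqrt{\N\kp}$ is distributed like the trace of a random element of a certain compact subgroup of $\mathrm{USp}(2g)$. In particular, it predicts (see \cite{CFS}) that
\begin{equation}
\label{eqn:ST}
\lim_{x\to\infty}\frac{1}{\pi_K(x)}\sum_{\N\kp\leq x}\frac{a_C(\kp)^2}{\N\kp}=\operatorname{rank}\End_K(J),
\end{equation}
where $\pi_K(x)=\#\{\kp\colon \N\kp\leq x\}$. So when $g$ is large, \eqref{eqn:Weil} should be far from the truth at most primes.

For elliptic curves over $\Q$, the Sato--Tate conjecture is a theorem \cite{BGHT}, and Thorner \cite{Thorner} deduced an effective error term from the work of Newton and Thorne \cite{NT}. For curves of genus 2 over totally real fields, the Hasse--Weil $L$-function has a meromorphic continuation \cite{BCGP}. These results rest on automorphy, which is not available for a general curve of larger genus. The effective forms of the conjecture in higher dimension, due to Bucur, Fit\'e, and Kedlaya \cite{BFK} and to Amri \cite{Amri}, assume analytic continuation and the Riemann hypothesis for all of the relevant $L$-functions.

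We prove an unconditional estimate that holds for every curve and saves a power of the genus over \eqref{eqn:Weil} unless the height of the curve is large. Assume from now on that $g\geq 2$. Let $\omega_C^2$ be the self-intersection of Zhang's admissible dualizing sheaf \cite{Zhang93}, normalized to be invariant under extension of $K$. If $h(C)$ is the stable Faltings height, then
\begin{equation}
\label{eqn:Noether}
0\leq\omega_C^2\leq 12h(C)+O(g)
\end{equation}
by \cite[Section 5]{Zhang93}, the Noether formula \cite{Faltings}, and Wilms's lower bound for the delta invariant \cite{Wilms}. An {\it isogeny factor} of $J$ is an abelian variety $B$ over $K$ that is $K$-isogenous to an abelian subvariety of $J$. We write $a_B(\kp)$ for its Frobenius trace, so that $a_J=a_C$. Sums and counts that involve these traces run over the primes at which $C$ has good reduction. The constants $c_1,c_2,\ldots$ are positive, absolute, and effective.

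\begin{theorem}
\label{thm:main}
Let $B$ be an isogeny factor of $J$ of dimension $r\geq 1$. There exist constants $c_1$ and $c_2$ such that if $x\geq g$ and $V\geq c_1\sqrt{r}$, then
\begin{equation}
\label{eqn:main1}
\sum_{\substack{\N\kp\leq x\\ |a_B(\kp)|\geq V\sqrt{x}}}\log\N\kp\leq c_2[K:\Q]\,\omega_C^2\Big(\frac{rgx}{V^4}+\frac{g^2(\log 2r)^3}{V^2}\Big).
\end{equation}
Consequently, there exists a constant $c_3$ such that if $V\geq 2c_1\sqrt r$, then
\begin{equation}
\label{eqn:main2}
\limsup_{x\to\infty}\frac{\#\{\N\kp\leq x\colon |a_B(\kp)|\geq V\sqrt{\N\kp}\}}{\pi_K(x)}\leq c_3[K:\Q]\frac{rg\,\omega_C^2}{V^4}.
\end{equation}
\end{theorem}

\begin{remark}
There is no hypothesis on the gonality, the automorphisms, or the bad reduction of $C$. For fixed $K$ and $B=J$, the bound \eqref{eqn:main2} improves on \eqref{eqn:Weil} at most primes as soon as $h(C)=o(g^2)$. If $h(C)\leq g^{1+o(1)}$, then it replaces $2g$ by $g^{3/4+\epsilon}$ outside a set of upper density at most $g^{-4\epsilon+o(1)}$.
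\end{remark}

\begin{remark}
The right side of \eqref{eqn:main1} cannot be divided by a positive power of $g$. Take $K=\Q(i)$, $C=X_0(N)$ with $N$ a large prime, and $B=J$. Then $g\sim N/12$ and $\omega_C^2=O(g\log g)$ \cite{MU}. The supersingular points give $\#C(\F_{p^2})\geq (p-1)(N+1)/12$ \cite{Ogg}. Hence every inert prime $p\in[N/100,N/50]$ is counted in \eqref{eqn:main1} when $x=(N/50)^2$ and $V=N/40$. The left side has order at least $g$, and the right side is $O(g(\log g)^4)$.
\end{remark}

Theorem \ref{thm:main} takes a simple form for curves that are given by an equation.

\begin{theorem}
\label{thm:plane}
Let $F\in\Z[X,Y]$ be absolutely irreducible of degree $n$, with coefficients bounded in absolute value by $H$. Let $C$ be the smooth projective model of $F=0$ over $\Q$, and suppose that $C$ has genus $g\geq 2$. There exists a constant $c_4$ such that
\begin{equation}
\label{eqn:plane1}
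\sum_{p\leq x}a_C(p)^2\log p\leq c_4\,g^{\frac32}(\log nH)^{\frac12}x^2,\qquad x\geq g^{\frac32}(\log nH)^5.
\end{equation}
Furthermore, there exists a constant $c_5$ such that if $0<\epsilon\leq 1$, then
\begin{equation}
\label{eqn:plane2}
\#\{p\colon |a_C(p)|\geq\epsilon p\}\leq c_5\,\epsilon^{-2}g^{\frac32}\log nH.
\end{equation}
\end{theorem}

\begin{remark}
Weil's bound gives \eqref{eqn:plane1} with the exponent $2$ in place of $\frac32$. The exponent cannot be lowered past $1$ in an estimate of this kind for curves with $h(C)\leq g^{1+o(1)}$, because the limit in \eqref{eqn:ST} equals $g$ for $X_0(N)$ with $N$ prime. Our method covers half of the distance between these exponents. It does not prove \eqref{eqn:ST}, and it says nothing new when $g$ is small.
\end{remark}

\begin{remark}
Weil's bound does not guarantee a single point on $C$ over $\F_p$ until $p$ is about $4g^2$. By \eqref{eqn:plane2}, there are only $O(g^{3/2}\log nH)$ primes of good reduction with $C(\Q_p)=\varnothing$.
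\end{remark}

In the same way, one obtains cancellation in character sums whose degree exceeds the square root of the modulus.

\begin{corollary}
\label{cor:char}
Let $f\in\Z[t]$ have degree $n\geq 5$, no repeated root, and coefficients bounded in absolute value by $H$. There exists a constant $c_6$ such that if $0<\epsilon\leq1$, then
\[
\Big|\sum_{t\in\F_p}\Big(\frac{f(t)}{p}\Big)\Big|<\epsilon p
\]
for all but at most $c_6\epsilon^{-2}n^{3/2}\log nH$ odd primes $p$.
\end{corollary}

\begin{proof}
The discriminant and the leading coefficient of $f$ have $O(n\log nH)$ prime divisors. At every other odd prime, the curve $C\colon y^2=f(t)$ has good reduction, and the sum differs from $-a_C(p)$ by at most 1. Discard the primes $p\leq 2/\epsilon$ and apply \eqref{eqn:plane2} with $\epsilon/2$.
\end{proof}

When an isogeny factor is known to satisfy the Sato--Tate conjecture, Theorem \ref{thm:main} limits how often it can be repeated.

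\begin{theorem}
\label{thm:mult}
Let $K=\Q$, and let $E$ be an elliptic curve over $\Q$. There exists a constant $c_7$ such that if $E^r$ is an isogeny factor of $J$, then $r\leq c_7(1+g\,\omega_C^2)^{1/3}$. In particular, if $C$ is as in Theorem \ref{thm:plane}, then $r=O(g^{2/3}(\log nH)^{1/3})$.
\end{theorem}

\begin{remark}
Ekedahl and Serre \cite{ES} asked whether the Jacobian of a curve of large genus can be isogenous to a product of elliptic curves. Kukulies \cite{Kukulies} and Chen, Lu, and Zuo \cite{CLZ} applied the Sato--Tate conjecture to this question. Theorem \ref{thm:mult} is uniform in $E$, and it assumes nothing about the complement of $E^r$ in $J$.
\end{remark}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:plane}, and \ref{thm:mult}}

Here we deduce the theorems from two propositions, whose proofs occupy the rest of the paper. All constants implied by $\ll$ and $O$ are absolute and effective. For a finite set $S$ of primes, we write $\theta(S)=\sum_{\kp\in S}\log\N\kp$.

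\subsection{Proof of Theorem \ref{thm:main}}

Let $R=\End_K(J)\otimes\R$. After choosing a complex embedding of $K$, we view $R$ as an algebra of operators on $H_1(J(\mathbb{C}),\R)$. The principal polarization makes this a Euclidean space of dimension $2g$, and the adjoint $\psi\mapsto\psi^\dagger$ is the Rosati involution. Write $\Tr$ for the trace, and put $\|\psi\|^2=\Tr(\psi^\dagger\psi)$. A {\it projection} is an element $\delta\in R$ with $\delta=\delta^2=\delta^\dagger$; its rank is $\Tr\delta$. The spectral projections of a self-adjoint element of $R$ are polynomials in that element, so they lie in $R$.

Reduction modulo a good prime $\kp$ preserves $\Tr$ and $\dagger$. Let $\pi_\kp$ be the Frobenius endomorphism of the reduction of $J$, and put $a_\delta(\kp)=\Tr(\delta\pi_\kp)$. Since $\pi_\kp\pi_\kp^\dagger=\N\kp$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eqn:Weil2}
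|a_\delta(\kp)|\leq (\Tr\delta)\sqrt{\N\kp}.
\end{equation}
Finally, define
\[
\kappa=\frac{[K:\Q]\,\omega_C^2}{2g-2}.
\]

\begin{proposition}
\label{prop:balanced}
There exists a positive semidefinite $T\in R$ with $\Tr T=\kappa$ that has the following property. Let $\delta$ be a projection of rank $\rho>0$ such that
\begin{equation}
\label{eqn:balanced}
\text{every eigenvalue of $\delta T\delta$ is at most $4\kappa/\rho$.}
\end{equation}
If $x\geq g$ and $V>\sqrt{128\rho}$, then
\[
\sum_{\substack{\N\kp\leq x\\ |a_\delta(\kp)|\geq V\sqrt x}}\log\N\kp\ll \kappa\Big(\frac{\rho g^2x}{V^4}+\frac{g^3}{V^2}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $e$ be the projection onto an abelian subvariety of $J$ that is isogenous to $B$. It has rank $2r$, and $a_e=a_B$. Put $\rho_j=2r/4^j$, and consider the operator $eTe$ on the image of $e$. Let $\delta_0$ be its spectral projection for the interval $[0,4\kappa/\rho_0]$. For $j\geq1$, let $\delta_j$ be its spectral projection for $(\kappa/\rho_j,4\kappa/\rho_j]$. Since $\Tr(eTe)\leq\kappa$, the rank of $\delta_j$ is at most $\rho_j$. Therefore each nonzero $\delta_j$ satisfies \eqref{eqn:balanced}, and $e=\delta_0+\cdots+\delta_{k-1}$ with $k\ll\log 2r$.

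Set
\[
V_j=V\Big(\frac1{20}\Big(\frac45\Big)^j+\frac1{2k}\Big),\qquad 0\leq j<k.
\]
Then $\sum_jV_j\leq V$. So if $|a_B(\kp)|\geq V\sqrt x$, then $|a_{\delta_j}(\kp)|\geq V_j\sqrt x$ for some $j$. If we take $c_1=321$, then $V_j^2>128\rho_j$ for all $j$, and Proposition \ref{prop:balanced} applies to each nonzero $\delta_j$. We obtain \eqref{eqn:main1} because
\[
\sum_j\frac{\rho_j}{V_j^4}\ll\frac{r}{V^4}\sum_{j\geq 0}\Big(\frac{625}{1024}\Big)^j\ll\frac r{V^4},\qquad\sum_j\frac1{V_j^2}\leq\frac{4k^3}{V^2}.
\]
For \eqref{eqn:main2}, cover the range $\sqrt x<\N\kp\leq x$ by the intervals $(y/2,y]$ with $y=x/2^i$. Apply \eqref{eqn:main1} with $y$ and $V/2$ in place of $x$ and $V$, and use $\pi_K(x)\sim x/\log x$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:plane} and \ref{thm:mult}}

We need a bound for the Faltings height that is linear in the genus.

\begin{proposition}
\label{prop:height}
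If $C$ is as in Theorem \ref{thm:plane}, then $h(C)\leq O(g\log nH)$. Hence $\omega_C^2\ll g\log nH$ by \eqref{eqn:Noether}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Write $\cL=\log nH$. We have $\cL\geq1$, and $\log 2g\ll\cL$ since $g\leq n^2$. Let $\theta(x,V)$ be the left side of \eqref{eqn:main1} with $B=J$. It vanishes for $V>2g$, and it is always $O(x)$. By Theorem \ref{thm:main} and Proposition \ref{prop:height},
\begin{equation}
\label{eqn:tail}
\theta(x,V)\ll g^3\cL\Big(\frac{x}{V^4}+\frac{(\log 2g)^3}{V^2}\Big),\qquad x\geq g,\quad V\geq c_1\sqrt g.
\end{equation}
Using \eqref{eqn:tail} when $V\geq c_1g^{3/4}\cL^{1/4}$, we find that
\[
\sum_{p\leq x}a_C(p)^2\log p=2x\int_0^{2g}V\theta(x,V)\,dV\ll g^{\frac32}\cL^{\frac12}x^2+g^3\cL^5x.
\]
This proves \eqref{eqn:plane1}.

Next, put $y=4c_1^2\epsilon^{-2}g^{3/2}\cL\log 2g$. For $x\geq y$, the primes $p\in(x/2,x]$ with $|a_C(p)|\geq\epsilon p$ are counted by $\theta(x,\epsilon\sqrt x/2)$. Summing \eqref{eqn:tail} over $x=2y,4y,\ldots$ gives
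\[
\sum_{\substack{p>y\\|a_C(p)|\geq\epsilon p}}\log p\ll\frac{g^3\cL(\log 2g)^3}{\epsilon^4y}\ll y.
\]
Including the primes $p\leq y$, we see that the left side of \eqref{eqn:plane2} is $O(y/\log y)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
We may assume that $r\geq 16c_1^2$. The primes with $|a_E(p)|\geq\sqrt p$ have density at least $\frac13$. This follows from \cite{BGHT} when $E$ has no complex multiplication, and from Hecke's equidistribution theorem otherwise. Thus \eqref{eqn:main2}, with $B=E^r$ and $V=r$, gives $\frac13\leq c_3g\omega_C^2/r^3$. The last assertion follows from Proposition \ref{prop:height}.
\end{proof}

\subsection{Outline for proofs of Propositions \ref{prop:balanced} and \ref{prop:height}}

On the reduction of $C\times C$ modulo $\kp$, the trace $a_\delta(\kp)$ is the degree of a line bundle $P_\delta$ on the graph of Frobenius. We use the arithmetic self-intersection of $P_\delta$ to define a height for divisors on $C\times C$, and we estimate this height in two ways. Section \ref{sec:heights} collects the intersection theory that we need. In Section \ref{sec:lower}, the arithmetic Hodge index theorem shows that a divisor has large height if its reductions contain the graph of Frobenius at many primes with large trace. In Section \ref{sec:upper}, Minkowski's theorem produces such a divisor with small height, at a cost that does not depend on the traces. We compare the two estimates in Section \ref{sec:proofs}, where we also prove Proposition \ref{prop:height}.

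Several of the ideas have predecessors. The Hodge index theorem on a single fiber gives the proof of \eqref{eqn:Weil} by Mattuck, Tate, and Grothendieck. Auxiliary functions adapted to the graph of Frobenius go back to Stepanov and Bombieri \cite{Bombieri}. Using such graphs at many primes at once is the basis of OpenAI's recent proof that Landau--Siegel zeros do not exist \cite{OpenAI}; see also Kerr \cite{Kerr}. Vojta \cite{Vojta} showed that curves on $C\times C$ in characteristic zero obey numerical constraints, and the graph of Frobenius can violate them; see \cite[Section 1.5]{Lazarsfeld}. Lemma \ref{lem:Hurwitz} is a simple constraint of this kind. Finally, the use of vertical divisors to bound $\omega_C^2$ from below is familiar at primes of bad reduction \cite{Zhang93}. Here the fibers of $C$ are smooth, and the reducible fibers belong to auxiliary curves.

\section{Properties of heights on $C\times C$}
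\label{sec:heights}

Let $X=C\times C$, with projections $p_1$ and $p_2$ and diagonal $\Delta$. Divisors are defined over $K$, and an integral curve need not be geometrically integral.

\subsection{Adelic line bundles}

We use Zhang's integrable adelic line bundles \cite{Zhang95} and their real linear combinations, written additively. We omit the bar to denote the underlying class on the generic fiber. The index $v$ runs over the primes and the complex embeddings of $K$, and a uniformizer at $\kp$ has absolute value $1/\N\kp$. With this normalization, $(\bar M\cdot\bar M'\mid Z)$ denotes the arithmetic intersection number on a divisor $Z$ of $X$, and $\bar L\cdot\bar M\cdot\bar M'$ denotes the one on $X$. At each $v$, there is a signed measure $\mu_v(\bar M,\bar M')$ on the analytification $X_v^{\mathrm{an}}$, namely the product of the two curvatures. Its total mass is $M\cdot M'$. We use the following standard facts.

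\begin{enumerate}
\item[(A)] Intersection numbers of nef adelic line bundles, on $X$ or on an integral curve, are nonnegative \cite{Zhang95}.

\item[(B)] (Chambert-Loir and Thuillier \cite{CT}.) If $s$ is a nonzero rational section of a line bundle $L$ on $X$, then
\[
\bar L\cdot\bar M\cdot\bar M'=(\bar M\cdot\bar M'\mid\dv s)-\sum_v\int\log\|s\|_v\,d\mu_v(\bar M,\bar M').
\]
The analogous formula holds on a curve.

\item[(C)] (Hodge index theorem; Faltings \cite{Faltings}, Hriljac \cite{Hriljac}, and Yuan and Zhang \cite{YZ}.) If $Z$ is an integral curve and $M\cdot Z=0$, then $(\bar M^2\mid Z)\leq0$.

\item[(D)] Let $\bar L$ be nef on $X$, with $L$ an ample line bundle. Let $\Lambda_\ell$ be the lattice of $s\in H^0(X,\ell L)$ with $\sup\|s\|_v\leq1$ at every finite $v$. Let $\Lambda_\ell'\subseteq\Lambda_\ell$ be subgroups of index at most $\exp(\beta\ell^3+o(\ell^3))$ as $\ell\to\infty$. Then there exist nonzero $s_\ell\in\Lambda_\ell'$ such that
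\[
\sum_{v\mid\infty}\log\sup\|s_\ell\|_v\leq\frac{2\beta}{L^2}\,\ell+o(\ell).
\]
\end{enumerate}

To see (D), note that $\Lambda_\ell$ has rank $(\frac12[K:\Q]L^2+o(1))\ell^2$ over $\Z$. By the arithmetic Hilbert--Samuel theorem \cite[Theorem 1.7]{Zhang95} and (A), the ratio of the volume of the unit ball to the covolume of $\Lambda_\ell$ is at least $\exp(-o(\ell^3))$. Now apply Minkowski's theorem to $\Lambda_\ell'$.

\subsection{Correspondences}

Let $\omega$ be the canonical class of $C$. Put $\xi=\omega/(2g-2)\in\mathrm{Pic}(C)\otimes\Q$ and $\xi_i=p_i^*\xi$. For a divisor $Z$ on $X$, let $d_i=d_i(Z)=Z\cdot\xi_i$ be its degree over the $i$-th factor. Let $\phi_Z\in\End_K(J)$ be the endomorphism induced by $P\mapsto Z|_{\{P\}\times C}$. We have Weil's formula, valid in every characteristic,
\begin{equation}
\label{eqn:intersection}
Z\cdot Z'=d_1(Z)d_2(Z')+d_2(Z)d_1(Z')-\Tr(\phi_Z\phi_{Z'}^\dagger).
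\end{equation}
The next lemma is where we use that $K$ has characteristic zero.

\begin{lemma}
\label{lem:Hurwitz}
If $Z\subseteq X$ is an integral curve with $d_1d_2\neq0$, then $\|\phi_Z\|^2\leq 2d_1(d_2+gd_1)$.
\end{lemma}

\begin{proof}
The geometric components of $Z$ are conjugate, so they have the same degrees. By the triangle inequality and homogeneity, it suffices to treat one of them, over $\bar K$. Since $p_2|_Z$ is separable, the adjunction and Riemann--Hurwitz formulas give
\[
Z^2+(2g-2)(d_1+d_2)=2p_a(Z)-2\geq(2g-2)d_2.
\]
By \eqref{eqn:intersection}, we have $\|\phi_Z\|^2=2d_1d_2-Z^2\leq2d_1d_2+(2g-2)d_1$.
\end{proof}

\subsection{Poincar\'e bundles}

Define $\iota\colon C\to J$ by $\iota(P)=(2g-2)P-\omega$. Let $\bar{\mathcal B}$ be the Poincar\'e bundle on $J\times J$ with its canonical metric, with the sign chosen so that its restriction to the diagonal is ample. For morphisms $f,f'$ from a projective variety to $J$, put
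\[
\langle f,f'\rangle=(2g-2)^{-2}(f,f')^*\bar{\mathcal B}.
\]
This adelic line bundle is symmetric and biadditive in $f$ and $f'$. It satisfies $\langle\psi f,f'\rangle=\langle f,\psi^\dagger f'\rangle$, and $\langle f,f\rangle$ is nef. We extend the notation by $\R$-linearity and define
\[
\bar Q=\langle\iota,\iota\rangle,\qquad\bar\xi=\frac{\bar Q}{2g},\qquad\bar P_\psi=\langle\psi\iota p_1,\iota p_2\rangle\quad(\psi\in R).
\]
Write $\bar Q_i=p_i^*\bar Q$ and $\bar\xi_i=p_i^*\bar\xi$. By the seesaw principle, $P_1=\xi_1+\xi_2-\Delta$. Restricting to the diagonal gives $Q=2g\xi$, so the notation $\bar\xi$ is consistent. The class $P_\psi$ has $d_1=d_2=0$ and induces the endomorphism $-\psi$. Thus
\begin{equation}
\label{eqn:Pdeg}
P_\psi\cdot Z=\Tr(\psi\phi_Z^\dagger),\qquad P_\psi^2=-\|\psi\|^2.
\end{equation}
Zhang's formula for the N\'eron--Tate height of a curve in its Jacobian \cite[Theorem 3.9]{Zhang95} states that $\bar Q^2=[K:\Q]\,g\,\omega_C^2/(g-1)$. Equivalently,
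\begin{equation}
\label{eqn:kappa}
\bar\xi\cdot\bar Q=\kappa.
\end{equation}

\begin{lemma}
\label{lem:curvature}
For every $\psi\in R$ and every $v$, we have $\mu_v(\bar P_\psi,\bar\xi_1)=\mu_v(\bar P_\psi,\bar\xi_2)=0$ and $\mu_v(\bar P_\psi,\bar P_\psi)\leq0$.
\end{lemma}

\begin{proof}
Represent each class $\alpha\in\mathrm{NS}(J\times J)\otimes\R$ by a symmetric real line bundle with its canonical metric, and let $\bar\alpha$ be the pullback to $X$ by $\iota\times\iota$. The bundles $\bar Q_1$, $\bar Q_2$, and $\bar P_\psi$ arise in this way. We claim that there are a measure space $(Y,\nu)$ mapping to $X_v^{\mathrm{an}}$ and symmetric bilinear forms $q_y$ on $\mathrm{NS}(J\times J)\otimes\R$, for $y\in Y$, such that
\begin{enumerate}
\item $\mu_v(\bar\alpha,\bar\alpha')$ is the pushforward of $q_y(\alpha,\alpha')\,d\nu(y)$,
\item $q_y(\alpha,\alpha')\geq0$ when $\alpha$ and $\alpha'$ are nef, and
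\item $q_y$ has at most one positive eigenvalue.
\end{enumerate}
If $v$ is archimedean, take $Y=X_v^{\mathrm{an}}$ and let $q_y(\alpha,\alpha)$ be the determinant of the curvature form at $y$. The determinant has signature $(1,3)$ on Hermitian $2\times2$ matrices, so the claim holds.

If $v$ is finite, we use Gubler's description of canonical measures \cite[Theorem 6.7]{Gubler}. Fix a strictly semistable alteration of $X$. For ample $\alpha$, the canonical measure on the alteration is a combination of the Lebesgue measures on finitely many simplices $\sigma$ of the skeleton. Up to a nonnegative factor independent of $\alpha$, the coefficient of $\sigma$ is
\[
\deg_{\mathcal H_\alpha}(S_\sigma)\,\det(b_\alpha|_\sigma).
\]
Here $S_\sigma$ is the closed stratum of dimension $2-\dim\sigma$ attached to $\sigma$. The ample class $\mathcal H_\alpha$ on the abelian part and the positive bilinear form $b_\alpha$ on the toric part come from the Raynaud uniformization, and both are linear in $\alpha$. When $\dim\sigma=0$, $1$, or $2$, the coefficient is respectively the intersection form of a surface, a product of two linear forms, or the determinant of a symmetric $2\times2$ matrix. Each of these has at most one positive eigenvalue and is nonnegative on pairs of nef classes. The claim follows by polarization.

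By scaling, we may assume that $\psi$ has operator norm at most 1. Then $t^2Q_1+Q_2+2tP_\psi$ comes from a nef class on $J\times J$ for every $t\in\R$. The function $q_y(Q_i,Q_i)$ is nonnegative and has integral $Q_i^2=0$, so it vanishes for almost all $y$. For such $y$, property (2) gives
\[
q_y(Q_1,Q_2)+2t\,q_y(Q_1,P_\psi)\geq0,\qquad t^2q_y(Q_1,Q_2)+2t\,q_y(Q_2,P_\psi)\geq0
\]
for all $t$. Hence $q_y(Q_i,P_\psi)=0$, which proves the first assertion. Now put $M=Q_1+Q_2$. If $q_y(M,M)>0$, then $q_y(P_\psi,P_\psi)\leq0$ by (3). If $q_y(M,M)=0$, then the same inequality follows from $q_y(M+2P_\psi,M-2P_\psi)\geq0$.
\end{proof}

We can now define the operator in Proposition \ref{prop:balanced}. The trace form on $R$ is nondegenerate, so there is a unique $T\in R$ such that
\[
\Tr(T\psi)=\bar\xi\cdot\langle\iota,\psi\iota\rangle\qquad\text{for all }\psi\in R.
\]
The right side is unchanged when $\psi$ is replaced by $\psi^\dagger$, so $T=T^\dagger$. If $\delta$ is a projection, then $\Tr(T\delta)=\bar\xi\cdot\langle\delta\iota,\delta\iota\rangle\geq0$ by (A). Applying this to the spectral projections of $T$, we see that $T$ is positive semidefinite. Finally, $\Tr T=\kappa$ by \eqref{eqn:kappa}.

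\begin{lemma}
\label{lem:formula}
If $\psi\in R$ and $Z$ is a divisor on $X$, then
\[
(\bar P_\psi\cdot\bar\xi_1\mid Z)=\Tr(T\psi^\dagger\phi_Z),\qquad(\bar P_\psi\cdot\bar\xi_2\mid Z)=\Tr(T\psi\phi_Z^\dagger).
\]
If $\delta$ is a projection, then $-\bar P_\delta^2\cdot\bar\xi_i=\Tr(T\delta)\leq\kappa$ for $i=1,2$.
\end{lemma}

\begin{proof}
Exchanging the factors of $X$ reduces the second formula to the first. We may assume that $Z$ is integral. If $Z$ is a fiber of $p_1$, then $\bar\xi_1|_Z$ is pulled back from a point, $P_\psi\cdot Z=0$, and $\phi_Z=0$, so both sides vanish.

Otherwise, let $u\colon Y\to C$ be the Galois closure of $p_1|_Z$, and let $v_1,\ldots,v_{d_1}\colon Y\to C$ be the conjugates of $p_2|_Z$. Each map $(u,v_j)\colon Y\to Z$ has degree $(\deg u)/d_1$. By the definition of $\phi_Z$, there exists $b\in J(K)$ such that $\sum_j\iota v_j=(\phi_Z\iota+b)u$. The projection formula gives
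\[
(\bar P_\psi\cdot\bar\xi_1\mid Z)=\frac1{\deg u}\sum_ju^*\bar\xi\cdot\langle\psi\iota u,\iota v_j\rangle=\bar\xi\cdot\langle\psi\iota,\phi_Z\iota\rangle+\bar\xi\cdot\langle\psi\iota,b\rangle.
\]
The first term is $\Tr(T\psi^\dagger\phi_Z)$. The bundle $\langle\psi\iota,b\rangle$ has zero curvature at every place. So by (B), the second term is $1/(2g-2)$ times the height of a canonical divisor with respect to $\langle\psi\iota,b\rangle$. This height is zero by biadditivity, because the images under $\iota$ of the points of a canonical divisor sum to zero.

Let $\psi'\in\End_K(J)$. Apply (B) to a rational section of a multiple of $P_{\psi'}$. The integrals vanish by Lemma \ref{lem:curvature}, so
\[
\bar P_{\psi'}\cdot\bar P_\psi\cdot\bar\xi_1=-\Tr(T\psi^\dagger\psi'),\qquad \bar P_{\psi'}\cdot\bar P_\psi\cdot\bar\xi_2=-\Tr(T\psi\psi'^\dagger).
\]
By linearity, this holds for all $\psi'\in R$. Take $\psi=\psi'=\delta$.
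\end{proof}

For a projection $\delta$, we define the height of a divisor $Z$ on $X$ by
\[
h_\delta(Z)=-(\bar P_\delta^2\mid Z).
\]

\section{A lower bound for the height}
\label{sec:lower}

\subsection{The graph of Frobenius}

Let $\kp$ be a prime of good reduction. Let $\mathcal X_\kp$ be the product of two copies of the smooth model of $C$ over the local ring of $K$ at $\kp$. The map $\iota$ and the Poincar\'e bundle extend to the smooth models of $C$ and $J$. Hence the metrics of $\bar\xi_i$ and $\bar P_\psi$ at $\kp$ are induced by real line bundles on $\mathcal X_\kp$.

Let $\Gamma_\kp$ be the graph of the $\N\kp$-power Frobenius in the special fiber. We intersect classes on $X$ with $\Gamma_\kp$ by specialization. By \eqref{eqn:intersection},
\begin{equation}
\label{eqn:Gamma}
\xi_1\cdot\Gamma_\kp=1,\qquad\xi_2\cdot\Gamma_\kp=\N\kp,\qquad P_\delta\cdot\Gamma_\kp=a_\delta(\kp),\qquad\Gamma_\kp^2=-(2g-2)\N\kp.
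\end{equation}
For an effective divisor $Z$ on $X$, let $m_\kp(Z)$ be the multiplicity along $\Gamma_\kp$ of its closure in the regular three-dimensional scheme $\mathcal X_\kp$. This is additive in $Z$.

Let $\cE_\kp$ be the exceptional divisor of the blowup of $\mathcal X_\kp$ along $\Gamma_\kp$. It defines an adelic metric $\bar\cE_\kp$ on the trivial bundle of $X$, which is trivial away from $\kp$.

\begin{lemma}
\label{lem:blowup}
Let $Z\subseteq X$ be an integral curve, and let $\bar M$ be a linear combination of $\bar\xi_1$, $\bar\xi_2$, and $\bar P_\delta$. Then
\begin{align*}
(\bar M\cdot\bar\cE_\kp\mid Z)&=m_\kp(Z)\,(M\cdot\Gamma_\kp)\log\N\kp,\\
(\bar\cE_\kp^2\mid Z)&=-\big(Z\cdot\Gamma_\kp+(2g-2)\N\kp\, m_\kp(Z)\big)\log\N\kp.
\end{align*}
\end{lemma}

\begin{proof}
The strict transform of the closure of $Z$ is its pullback minus $m_\kp(Z)\cE_\kp$. If $\alpha$ and $\alpha'$ are pulled back from $\mathcal X_\kp$, then the usual formulas for the blowup of a smooth curve in a threefold give, as degrees over $\F_\kp$,
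\[
\alpha\cdot\alpha'\cdot\cE_\kp=0,\qquad\alpha\cdot\cE_\kp^2=-\alpha\cdot\Gamma_\kp,\qquad\cE_\kp^3=-\deg N_{\Gamma_\kp/\mathcal X_\kp}.
\]
The special fiber has trivial normal bundle, so $\deg N_{\Gamma_\kp/\mathcal X_\kp}=\Gamma_\kp^2$. The lemma follows from \eqref{eqn:Gamma}.
\end{proof}

\subsection{An application of the Hodge index theorem}

\begin{proposition}
\label{prop:lower}
Let $\delta$ be a projection of rank $\rho>0$ that satisfies \eqref{eqn:balanced}. Let $x\geq g$ and $V\geq4\sqrt\rho$. Let $S$ be a set of primes of good reduction such that $\N\kp\leq x$ and $|a_\delta(\kp)|\geq V\sqrt x$ for all $\kp\in S$. If $Z$ is an effective divisor on $X$, then
\[
h_\delta(Z)\geq\frac{V^2}{8g}\sum_{\kp\in S}\Big(m_\kp(Z)-\frac{Z\cdot\Gamma_\kp}{2gx}\Big)\log\N\kp-8\kappa\big(d_2(Z)+g\,d_1(Z)\big).
\]
\end{proposition}

\begin{proof}
Both sides are additive in $Z$, so we may assume that $Z$ is integral. We first find $i\in\{1,2\}$ and $t\in\R$ such that $\bar M=\bar P_\delta-t\bar\xi_i$ satisfies
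\begin{gather}
\label{eqn:M1}
M\cdot Z=0,\qquad|M\cdot\Gamma_\kp|\geq\tfrac12V\sqrt x\quad(\kp\in S),\\
\label{eqn:M2}
h_\delta(Z)\geq-(\bar M^2\mid Z)-8\kappa(d_2+gd_1).
\end{gather}
If $d_1d_2=0$, then $Z$ is a fiber and $\phi_Z=0$, so we can take $t=0$.

Suppose that $d_1d_2\neq0$. Take $i=1$ if $d_2\leq xd_1$, and take $i=2$ otherwise. Put $t=(P_\delta\cdot Z)/d_i$, so that $M\cdot Z=0$. By \eqref{eqn:Pdeg} and Lemma \ref{lem:Hurwitz},
\begin{equation}
\label{eqn:t}
t^2\leq\frac{\rho\|\phi_Z\|^2}{d_i^2}\leq\frac{2\rho d_1(d_2+gd_1)}{d_i^2}.
\end{equation}
Since $g\leq x$, this gives $t^2\leq4\rho x$ when $i=1$ and $t^2\leq4\rho/x$ when $i=2$. In both cases, \eqref{eqn:Gamma} shows that $|t\,\xi_i\cdot\Gamma_\kp|\leq2\sqrt{\rho x}\leq\frac12V\sqrt x$ for $\kp\in S$. This proves \eqref{eqn:M1}.

The operators $T^{1/2}\delta T^{1/2}$ and $\delta T\delta$ have the same nonzero eigenvalues. So \eqref{eqn:balanced} implies that
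\[
\|T\delta\|^2=\Tr(T\cdot T^{1/2}\delta T^{1/2})\leq\frac{4\kappa^2}{\rho}.
\]
Note that $d_i\geq d_1$. By \eqref{eqn:t} and Lemmas \ref{lem:formula} and \ref{lem:Hurwitz},
\[
2\,|t|\,|(\bar P_\delta\cdot\bar\xi_i\mid Z)|\leq2\cdot\frac{\sqrt\rho\,\|\phi_Z\|}{d_1}\cdot\frac{2\kappa}{\sqrt\rho}\|\phi_Z\|\leq8\kappa(d_2+gd_1).
\]
We obtain \eqref{eqn:M2} by expanding $(\bar M^2\mid Z)$, because $(\bar\xi_i^2\mid Z)\geq0$ by (A).

Now put $u=V/(4g\sqrt x)$, and let $u_\kp=\pm u$ have the sign of $M\cdot\Gamma_\kp$. We apply (C) to $\bar M+\sum_{\kp\in S}u_\kp\bar\cE_\kp$. Exceptional divisors over distinct primes do not meet. By Lemma \ref{lem:blowup} and \eqref{eqn:M1},
\begin{align*}
-(\bar M^2\mid Z)&\geq\sum_{\kp\in S}\Big(2u\,m_\kp(Z)|M\cdot\Gamma_\kp|-u^2\big(Z\cdot\Gamma_\kp+(2g-2)\N\kp\,m_\kp(Z)\big)\Big)\log\N\kp\\
&\geq\sum_{\kp\in S}\Big((uV\sqrt x-2gxu^2)\,m_\kp(Z)-u^2\,Z\cdot\Gamma_\kp\Big)\log\N\kp.
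\end{align*}
Here $uV\sqrt x-2gxu^2=V^2/(8g)$ and $u^2=V^2/(16g^2x)$. Combining this with \eqref{eqn:M2} completes the proof.
\end{proof}

\section{Divisors of small height}
\label{sec:upper}

We now construct divisors that have large multiplicity along many graphs of Frobenius. The traces play no role in this section.

\begin{proposition}
\label{prop:upper}
Let $\delta$ be a projection of rank $\rho$. Let $x,w\geq1$ be rational, and put $m=2w/g$. Let $S$ be a set of primes of good reduction with $\N\kp\leq x$ for all $\kp\in S$. For a sequence of integers $\ell\to\infty$, there exist an effective divisor $Z_\ell$ of class $\ell(x\xi_1+w\xi_2)$ and integers $k_\kp=k_\kp(\ell)\geq0$ such that $m_\kp(Z_\ell)\geq m\ell-k_\kp$ for all $\kp\in S$ and
\[
h_\delta(Z_\ell)\leq\big(\kappa(x+w)+2\rho m^2\theta(S)\big)\ell-\rho\sum_{\kp\in S}k_\kp\log\N\kp+o(\ell).
\]
\end{proposition}

\begin{proof}
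The class $\bar L=x\bar\xi_1+w\bar\xi_2$ is nef, and $L$ is ample with $L^2=2xw$. Let $\ell$ run over the multiples of a fixed integer, chosen so that $\ell\bar L$ is an adelic line bundle, its metric at each $\kp\in S$ comes from a line bundle on $\mathcal X_\kp$, and $m\ell\in\Z$. Fact (D) is homogeneous in $\bar L$, so it applies along this sequence. The elements of $\Lambda_\ell$ extend to sections over $\mathcal X_\kp$.

Let $I_\kp$ be the ideal of $\Gamma_\kp$ in $\mathcal X_\kp$. The conormal bundle $I_\kp/I_\kp^2$ has a trivial line subbundle, generated by a uniformizer, and the quotient has degree $(2g-2)\N\kp\leq2gx$. Hence $I_\kp^k/I_\kp^{k+1}=\mathrm{Sym}^k(I_\kp/I_\kp^2)$ has a filtration whose quotients are line bundles of degrees at most $2gxj$, for $0\leq j\leq k$. Also, $L\cdot\Gamma_\kp=x+w\N\kp\leq2xw$. A line bundle of degree at most $d\geq 0$ on $\Gamma_\kp$ has at most $d+1$ independent sections. Therefore the length of $H^0(\mathcal X_\kp,\ell L\otimes\cO/I_\kp^{m\ell})$ is at most
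\[
\sum_{0\leq k<m\ell}\,\sum_{j=0}^k(2xw\ell+2gxj+1)=\Big(xwm^2+\frac{gxm^3}{3}+o(1)\Big)\ell^3=\Big(\frac53xwm^2+o(1)\Big)\ell^3.
\]

Let $\Lambda_\ell'$ consist of the sections in $\Lambda_\ell$ that vanish modulo $I_\kp^{m\ell}$ for every $\kp\in S$. The bound above shows that (D) applies with $\beta=2xwm^2\theta(S)$. We obtain a nonzero $s\in\Lambda_\ell'$ with
\begin{equation}
\label{eqn:small}
\sum_{v\mid\infty}\log\sup\|s\|_v\leq2m^2\theta(S)\ell+o(\ell).
\end{equation}
Let $Z_\ell$ be the divisor of $s$ on $X$, and let $k_\kp$ be the order of $s$ along the special fiber of $\mathcal X_\kp$. That fiber has multiplicity one along $\Gamma_\kp$, so $m_\kp(Z_\ell)+k_\kp\geq m\ell$. Moreover, $\sup\|s\|_\kp\leq\N\kp^{-k_\kp}$ for $\kp\in S$, and $\sup\|s\|_v\leq1$ at the other finite places.

By Lemma \ref{lem:curvature} and \eqref{eqn:Pdeg}, each $-\mu_v(\bar P_\delta,\bar P_\delta)$ is a nonnegative measure of mass $\rho$. Thus (B) gives
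\[
h_\delta(Z_\ell)\leq-\ell\,\bar L\cdot\bar P_\delta^2+\rho\sum_v\log\sup\|s\|_v.
\]
The first term is at most $\kappa(x+w)\ell$ by Lemma \ref{lem:formula}. The proposition follows from \eqref{eqn:small} and the bounds at the finite places.
\end{proof}

\section{Proof of Propositions \ref{prop:balanced} and \ref{prop:height}}
\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:balanced}]
Let $T$ be as in Section \ref{sec:heights}, and let $S$ be the set of primes in the sum. By increasing $x$ and decreasing $V$ slightly, we may assume that both are rational, while keeping $V^2>128\rho$ and $|a_\delta(\kp)|\geq V\sqrt x$ for $\kp\in S$. We may also assume that $S$ is nonempty. Then $V\leq\rho\leq2g$ by \eqref{eqn:Weil2}, so
\begin{equation}
\label{eqn:absorb}
\frac{V^2}{8g}\leq\rho.
\end{equation}

Choose
\[
w=\frac{V^2}{128\rho}\geq1,\qquad m=\frac{2w}{g}=\frac{V^2}{64\rho g},
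\]
and let $Z_\ell$ be given by Proposition \ref{prop:upper}. We have $d_1(Z_\ell)=w\ell$, $d_2(Z_\ell)=x\ell$, and $Z_\ell\cdot\Gamma_\kp\leq2xw\ell=gxm\ell$ for $\kp\in S$. Proposition \ref{prop:lower} therefore yields
\[
h_\delta(Z_\ell)\geq\frac{V^2m}{16g}\theta(S)\ell-\frac{V^2}{8g}\sum_{\kp\in S}k_\kp\log\N\kp-8\kappa(x+gw)\ell.
\]
We compare this with the upper bound in Proposition \ref{prop:upper}. By \eqref{eqn:absorb}, we can discard the terms that involve $k_\kp$. Dividing by $\ell$ and letting $\ell\to\infty$, we arrive at
\[
\frac{V^4}{2048\rho g^2}\,\theta(S)=\Big(\frac{V^2m}{16g}-2\rho m^2\Big)\theta(S)\leq9\kappa(x+gw)=9\kappa\Big(x+\frac{gV^2}{128\rho}\Big).
\]
This is the desired bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
We may assume that $F$ is primitive. Let $(n_1,n_2)$ be its bidegree. Let $\cO$ be the ring of integers of a number field $K'$ over which $C$ has semistable reduction, and let $\mathcal Y\subseteq(\mathbb P^1\times\mathbb P^1)_\cO$ be defined by $F$. By adjunction, the global sections of the dualizing sheaf of $\mathcal Y$ over $\cO$ are the forms
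\begin{equation}
\label{eqn:eta}
\eta=\frac{G\,dX}{\partial F/\partial Y},\qquad G\in\cO[X,Y]\text{ of bidegree at most }(n_1-2,n_2-2).
\end{equation}
By blowing up closed points of the regular semistable model of $C$, we obtain a regular model $\mathcal C$ that maps to $\mathcal Y$. These blowups do not change the module $\mathcal W=H^0(\mathcal C,\omega_{\mathcal C/\cO})$. Thus $[K':\Q]h(C)$ is the arithmetic degree of $\det\mathcal W$, for the norms $\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta$ at the complex embeddings. The trace map of duality for the birational morphism $\mathcal C\to\mathcal Y$ shows that every $\eta\in\mathcal W$ has the form \eqref{eqn:eta}.

Fix a complex embedding, and let $\eta$ be a holomorphic form on $C(\mathbb C)$, written as in \eqref{eqn:eta} with $G\in\mathbb C[X,Y]$. For all but finitely many $z\in\mathbb C$, the polynomial $F(z,Y)$ has $n_2$ distinct roots $y_j$. Put $f_j(z)=(\eta/dX)(z,y_j)$. By Lagrange interpolation,
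\[
G(z,y)=F(z,y)\sum_{j=1}^{n_2}\frac{f_j(z)}{y-y_j}.
\]
We integrate over the unit bidisc with respect to Lebesgue measure. There $|F|\leq(n+1)^2H$, and $\int_{|y|<1}|y-y_j|^{-1}\leq2\pi$. By the Cauchy--Schwarz inequality,
\[
\int_{|z|<1}\int_{|y|<1}|G|\leq2\pi(n+1)^2H\int_{|z|<1}\sum_j|f_j(z)|\leq2\pi(n+1)^2H\sqrt{\pi n}\,\|\eta\|.
\]
The coefficient of $X^aY^b$ in $G$ equals $\pi^{-2}(a+1)(b+1)$ times the integral of $G\,\bar z^a\bar y^b$ over the bidisc. So the coefficient vector of $G$ has Euclidean norm at most $(nH)^{c_8}\|\eta\|$ for some constant $c_8$.

Choose $g$ of the coefficients of $G$ that are linearly independent on $\mathcal W$. Their exterior product is a nonzero homomorphism $\det\mathcal W\to\cO$, whose norm at each complex embedding is at most $(nH)^{c_8g}$. The product formula gives $h(C)\leq c_8\,g\log nH$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amri} M.~A. Amri. Effective Chebotarev--Sato--Tate distribution for abelian varieties with applications. arXiv:2610.36464, 2026.

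\bibitem{BGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, and R.~Taylor. A family of Calabi--Yau varieties and potential automorphy II. {\em Publ. Res. Inst. Math. Sci.}, 47:29--98, 2011.

\bibitem{Bombieri} E.~Bombieri. Counting points on curves over finite fields (d'apr\`es S.~A. Stepanov). {\em S\'eminaire Bourbaki}, Exp. 430, 1973.

\bibitem{BCGP} G.~Boxer, F.~Calegari, T.~Gee, and V.~Pilloni. Abelian surfaces over totally real fields are potentially modular. {\em Publ. Math. IH\'ES}, 134:153--501, 2021.

\bibitem{BFK} A.~Bucur, F.~Fit\'e, and K.~S. Kedlaya. Effective Sato--Tate conjecture for abelian varieties and applications. {\em J. Eur. Math. Soc.}, 26, 2024.

\bibitem{CT} A.~Chambert-Loir and A.~Thuillier. Mesures de Mahler et \'equidistribution logarithmique. {\em Ann. Inst. Fourier}, 59:977--1014, 2009.

\bibitem{CLZ} K.~Chen, X.~Lu, and K.~Zuo. On a question of Ekedahl and Serre. Preprint.

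\bibitem{CFS} E.~Costa, F.~Fit\'e, and A.~V. Sutherland. Arithmetic invariants from Sato--Tate moments. {\em C. R. Math. Acad. Sci. Paris}, 357:823--826, 2019.

\bibitem{ES} T.~Ekedahl and J.-P. Serre. Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable. {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 317:509--513, 1993.

\bibitem{Faltings} G.~Faltings. Calculus on arithmetic surfaces. {\em Ann. of Math. (2)}, 119:387--424, 1984.

\bibitem{Gubler} W.~Gubler. Non-archimedean canonical measures on abelian varieties. {\em Compos. Math.}, 146:683--730, 2010.

\bibitem{Hriljac} P.~Hriljac. Heights and Arakelov's intersection theory. {\em Amer. J. Math.}, 107:23--38, 1985.

\bibitem{Kerr} B.~Kerr. A simpler proof that there are no Landau--Siegel zeros. arXiv:2610.21099, 2026.

\bibitem{Kukulies} S.~Kukulies. On Shimura curves in the Schottky locus. {\em J. Algebraic Geom.}, 19:371--397, 2010.

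\bibitem{Lazarsfeld} R.~Lazarsfeld. {\em Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{MU} P.~Michel and E.~Ullmo. Points de petite hauteur sur les courbes modulaires $X_0(N)$. {\em Invent. Math.}, 131:645--674, 1998.

\bibitem{NT} J.~Newton and J.~A. Thorne. Symmetric power functoriality for holomorphic modular forms, I and II. {\em Publ. Math. IH\'ES}, 134:1--116 and 117--152, 2021.

\bibitem{Ogg} A.~P. Ogg. Hyperelliptic modular curves. {\em Bull. Soc. Math. France}, 102:449--462, 1974.

\bibitem{OpenAI} OpenAI. Uniform exclusion of Landau--Siegel zeros. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Serre} J.-P. Serre. {\em Lectures on $N_X(p)$}. CRC Press, 2012.

\bibitem{Thorner} J.~Thorner. Effective forms of the Sato--Tate conjecture. {\em Res. Math. Sci.}, 8, 2021. arXiv:2002.10450.

\bibitem{Vojta} P.~Vojta. Mordell's conjecture over function fields. {\em Invent. Math.}, 98:115--138, 1989.

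\bibitem{Wilms} R.~Wilms. New explicit formulas for Faltings' delta-invariant. {\em Invent. Math.}, 209:481--539, 2017.

\bibitem{YZ} X.~Yuan and S.-W. Zhang. The arithmetic Hodge index theorem for adelic line bundles. {\em Math. Ann.}, 367:1123--1171, 2017.

\bibitem{Zhang93} S.-W. Zhang. Admissible pairing on a curve. {\em Invent. Math.}, 112:171--193, 1993.

\bibitem{Zhang95} S.-W. Zhang. Small points and adelic metrics. {\em J. Algebraic Geom.}, 4:281--300, 1995.

\end{thebibliography}

\end{document}
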